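\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pl}{\mathbb{P}^1}
\newcommand{\hh}{\hat{h}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newenvironment{Rem}{\medskip\noindent{\bf Remark.}}{\medskip}
\numberwithin{equation}{section}

\begin{document}
\title{Progressions on elliptic curves and polynomial bounds in the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G05; Secondary 11G50, 11B25.}
\keywords{Elliptic curves, arithmetic progressions, Bremner's conjecture.}

\begin{abstract}
We show that $N$ points of a complex elliptic curve whose $x$-coordinates are in
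arithmetic progression generate a group of rank at least $N^{1/6-o(1)}$,
uniformly in the curve and the progression. The earlier bounds in this
generality rest on the uniform Mordell--Lang theorem and are logarithmic in $N$.
The proof plays the Euclidean geometry of the Mordell--Weil lattice against the
$p$-adic logarithms of points in a single residue class. It applies equally when
the progression is replaced by consecutive values of a rational function.
\end{abstract}
\maketitle

\section{Introduction}
We prove a polynomial form of Bremner's conjecture, valid for all elliptic curves
over $\C$: the length of an arithmetic progression of $x$-coordinates is at most a
fixed power of the rank of the group generated by the corresponding points. We
first show that a long progression of small rank must be defined by algebraic
numbers of small degree and small height. We then exclude such progressions by a
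$p$-adic argument with finite differences.

\subsection{Progressions and ranks}
Let $E$ be an elliptic curve over $\C$ in Weierstrass form. Let $P_1,\dotsc,P_N$
be points of $E$ whose $x$-coordinates form a non-constant arithmetic progression.
Suppose that they generate a group of rank at most $r$, where $r\geq 2$. We show
(Cor.\ \ref{cor:bremner}) that
\begin{equation}\label{eq:intro}
N\ll r^6(\log r)^3,
\end{equation}
with an absolute implied constant. More generally, (\ref{eq:intro}) holds whenever
$x(P_j)=q(j)$ for a non-constant rational function $q\in\C(t)$, with a constant
depending only on the degree of $q$ (Thm.\ \ref{thm:main}). This covers the
sequences of consecutive squares of \cite{KS}, as well as progressions on quartic
models.

Bremner \cite{Br} observed that rational points in progression tend to be
independent, and conjectured that long progressions force large rank; see also
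\cite{BST}. Garcia-Fritz and Pasten \cite{GFP} proved that $N\leq C^{r+1}$, with
$C$ depending on the $j$-invariant. That dependence is removed by the uniform
Mordell--Lang theorem \cite{GGK}; see \cite{GFP2}, \cite{GFP3}. Harrison, Mudgal
and Schmidt (\cite{HMS}, \S 2.1) obtain $N\leq C^{r+1}$, with $C$ absolute, for
subgroups of finite rank on any complex elliptic curve. Choi \cite{Choi} treats
rational points by means of gap principles. All of these bounds are exponential in
$r$.

Over $\C$ there are progressions of every length, so no bound can be better than
linear in $r$. Bremner's observation suggests that a linear bound is the truth; we
do not prove this. Nor do we treat $y$-coordinates or geometric progressions, for
which \cite{HMS} gives exponential bounds.

\subsection{Points in a residue class}
By specialization we may assume that the curve and the progression are defined
over a number field $K$. The difficulty is that nothing is known about $K$. Its
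degree may be so large that no single place contributes appreciably to a height.

Our first step is to bound this degree in terms of the rank. Let $p$ be an
auxiliary prime, and let $j$ run through a residue class modulo $p$. Up to sign,
the $p$-adic logarithm of $P_j$ is then an analytic function of $j$. Each Galois
conjugate of the progression gives such a function, and each of these functions
comes from a linear form on the same group of rank at most $r$. The signs vary
uncontrollably with $j$ and with the conjugate. We remove them by squaring. Any
$r(r+1)/2+1$ of the squares are linearly dependent at the integers $j$, whereas a
Wronskian shows that a combination of them has few zeros. It follows that
$[K:\Q]\ll r^2$.

The second step bounds the height. Every signed sum of $m$ of the points $P_j$ can
be computed by interpolation. If the height of the progression is large, this
shows that the sum is no longer, up to a constant factor, than a sum of $m$
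orthogonal vectors would be. That is impossible in dimension $r$ once $m/r$ is
large.

At this stage we know that the lattice generated by the $P_j$ has no very short
vectors, and that the $P_j$ are not very long. We now apply a chain of difference
operators to the points in one residue class. The result is a descending chain of
sublattices, two consecutive members of which must have the same rank. The index
of one in the other is divisible by a large power of $p$, because high differences
of an analytic function are $p$-adically small. On the other hand, the operators
can be chosen with such small coefficients that the index is less than this power
of $p$.

\subsection{Relation to other work}
Quasi-orthogonality in the Mordell--Weil lattice, combined with the restriction to
a residue class modulo an auxiliary prime, was used by Helfgott and Venkatesh
\cite{HV} to count integral points. Bounding the zeros of $p$-adic logarithms is
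the method of Chabauty and Coleman \cite{Co}. Differential operators are applied to
quadratic expressions in $p$-adic integrals in \cite{BD}. The plan of bounding
first a height and a degree is familiar from \cite{BMZ}. The use of high
differences goes back to P\'olya \cite{Po}, and our operators are the products with
which Atkinson \cite{At} attacked a problem of Erd\H{o}s and Szekeres. We quote two
substantial results on small heights; they are stated in \S\ref{subs:ell}.

For points over a number field of bounded degree, the strong Bombieri--Lang
conjecture implies that $N$ is bounded outright: apply \cite{CHM}, \cite{Pa} to the
curve of genus two in \cite{GFP2}, \S 3. A proof of that conjecture has recently
been announced \cite{OA}. A bound of this kind necessarily depends on the degree,
and does not yield (\ref{eq:intro}). We make no use of it.

\section{Notation and preliminaries}
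Throughout, $d$ is a positive integer. Implied constants depend at most on $d$.

\subsection{Heights and discs}
We write $h$ for the absolute logarithmic Weil height. The height of a non-zero
polynomial is the projective height of its vector of coefficients. Every root
$\alpha$ of a non-zero polynomial $\Theta$ satisfies
$h(\alpha)\leq h(\Theta)+\log 2$.

The letter $p$ always denotes an odd prime. The absolute value on $\C_p$ is
normalized by $|p|=1/p$, so that $|m!|\geq p^{-m/2}$. Whenever a prime has been
chosen, we fix an embedding $\Qb\subset\C_p$. For $a\in\Z$ we put
\[\mathcal{D}_a=\{t\in\C_p:|t-a|<1\}.\]
The discs $\mathcal{D}_1,\dotsc,\mathcal{D}_p$ are disjoint. A function on a disc
is {\em analytic} if it is given by one convergent power series on the whole disc.
If $f$ is analytic and has no zeros on $\mathcal{D}_a$, then $f/f(a)$ is a power
series in $t-a$ with integral coefficients. In particular $|f(t)-f(a)|<|f(a)|$, and
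$f$ has an analytic inverse and an analytic square root.

\subsection{Elliptic curves}\label{subs:ell}
We work with the Legendre form
\[E:\ y^2=g(x),\qquad g(x)=x(x-1)(x-\lambda),\qquad \lambda\neq 0,1.\]
Suppose that $\lambda\in\Qb$. We normalize the canonical height by
$\hh(P)=\lim 4^{-n}h(x(2^nP))$. It is invariant under Galois conjugation, and
$\hh^{1/2}$ extends to a Euclidean norm on $E(\Qb)\otimes\R$. By \cite{Zi},
\begin{equation}\label{eq:zimmer}
|\hh(P)-h(x(P))|\ll 1+h(\lambda).
\end{equation}
The quantities $1+h(\lambda)$, $1+h(j(E))$ and $\max(1,h_{\mathrm{Fal}}(E))$ are
within absolute constant factors of each other; here $h_{\mathrm{Fal}}$ is the
stable Faltings height (see \cite{Si2}). We may therefore state the next two
results in terms of $h(\lambda)$.

\begin{prop}\label{prop:ggk}
Let $Y\subset E\times E$ be an irreducible curve over $\Qb$ that is not a translate
of an elliptic curve. There are $c,c'>0$, depending only on the degree of $Y$ for
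the product polarization, such that at most $c'$ points $(P,P')\in Y(\Qb)$ satisfy
\[\hh(P)+\hh(P')\leq c\,(1+h(\lambda)).\]
\end{prop}
\begin{proof}
This is the gap principle of Gao, Ge and K\"uhne (\cite{GGK}, Thm.\ 1.2) for a
curve in $E\times E$.
\end{proof}

\begin{prop}\label{prop:masser}
There is an absolute constant $\kappa$ with the following property. If $E$ and a
non-torsion point $P$ are defined over a number field of degree $D$, then
\[\hh(P)\geq \bigl(2D(1+h(\lambda))\bigr)^{-\kappa}.\]
\end{prop}
\begin{proof}
Bounds of this type are due to Masser \cite{Ma}. The statement is a weak form of
the results of David \cite{Da} and of Gaudron and R\'emond \cite{GR}.
\end{proof}

We shall need the $p$-adic logarithm with no hypothesis on the reduction of $E$.

\begin{lem}\label{lem:log}
Let $\lambda\in\C_p\setminus\{0,1\}$. There is a homomorphism
$\log_E:E(\C_p)\to\C_p$ with the following property. Let $q\in\C_p(t)$ omit the
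values $0,1,\lambda,\infty$ on $\mathcal{D}_a$, let $y(t)$ be an analytic square
root of $g(q(t))$, and put $P(t)=(q(t),y(t))$. Then $\log_E P(t)$ is analytic on
$\mathcal{D}_a$, with derivative $q'(t)/y(t)$.
\end{lem}
\begin{proof}
Dividing $x$ by $\lambda$ replaces $\lambda$ by $1/\lambda$ and multiplies $dx/y$
by a constant. We may thus assume that $|\lambda|\leq 1$. The origin and the points
with $|x|>1$ then form a subgroup $E_1$, which the parameter $z=-x/y$ identifies
with the formal group on $|z|<1$ (\cite{Si1}, Ch.\ IV and VII). Let $\log_E$ be
twice the formal logarithm on $E_1$. Since $\C_p$ is divisible, it extends to a
homomorphism on $E(\C_p)$.

We claim that $P(t)-P(a)\in E_1$ for all $t\in\mathcal{D}_a$. Let $e$ run through
$0,1,\lambda$. We have $|q(t)-q(a)|<\min_e|q(a)-e|$ and $|y(t)+y(a)|=|y(a)|$. If
$q(t)=q(a)$, it follows that $P(t)=P(a)$. Otherwise, the slope $\mu$ of the line
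through $P(t)$ and $-P(a)$ satisfies
\[|\mu|^2>\frac{\prod_e|q(a)-e|}{\min_e|q(a)-e|^2}\geq\max_e|q(a)-e|
\geq\max(1,|q(a)|).\]
Since $|q(t)|=|q(a)|$, the number $x(P(t)-P(a))=\mu^2+1+\lambda-q(t)-q(a)$ has
absolute value greater than $1$. This proves the claim.

The function $z(P(t)-P(a))$ is a quotient of analytic functions and has absolute
value less than $1$. Hence it is analytic, and so is its composition with the formal
logarithm. The formula for the derivative follows from the invariance of $dx/y$
under translation.
\end{proof}

\subsection{Runs and the double cover}\label{subs:runs}
Let $\lambda\in\Qb\setminus\{0,1\}$. Let $q=u/v\in\Qb(t)$ have degree $d$, where
$u$ and $v$ are coprime polynomials and $v$ is monic. By a {\em run of length
$N\geq 2$} we mean a sequence of points $P_1,\dotsc,P_N\in E(\Qb)$ with
\[x(P_j)=q(j)\neq\infty\qquad(1\leq j\leq N).\]
We write $\Gamma$ for the group that they generate, and $r$ for a positive integer
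such that $\Gamma$ has rank at most $r$. Let $K$ be the field generated by
$\lambda$ and the coefficients of $u$ and $v$. Let $h(q)$ be the projective height
of the vector formed by those coefficients, and put
\[H=1+h(\lambda)+h(q).\]

Define
\[F=uv(u-v)(u-\lambda v),\qquad V=u'v-uv',\qquad M=VF,\qquad
M_1=V'F-\tfrac12 VF'.\]
Then $g(q)=F/v^4$, $\deg F\leq 4d$, $\deg M\leq 6d$ and $\deg M_1<6d$. Further,
\begin{equation}\label{eq:R}
R:=\frac{(q')^2}{g(q)}=\frac{V^2}{F}=\frac{V^3}{M},\qquad
\frac{R'}{2R}=\frac{M_1}{M}.
\end{equation}
There is no non-constant map $\Pl\to E$. Hence $F$ is not a square in $\Qb(t)$, and
neither is $R$. We write $F_0$ for the monic squarefree polynomial such that
$F/F_0$ is a square in $\Qb[t]$.

Let $C$ be the smooth projective curve with equation $w^2=F(t)$. The pair $(C,t)$
depends only on $F_0$. The map
\[\pi=(q,\,w/v^2):C\to E\]
has degree $d$, and it carries the involution $w\mapsto -w$ to multiplication by
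$-1$.

\section{The degree and the height of a run}
\subsection{Bounding the degree}
We wish to show that $F_0$ has few Galois conjugates. This suffices to control $K$,
by the following lemma.

\begin{lem}\label{lem:tamme}
A given polynomial $F_0$ arises from only $O(1)$ pairs $(\lambda,q)$ with
$\deg q=d$.
\end{lem}
\begin{proof}
Each pair gives a subfield $\pi^*\Qb(E)$ of $\Qb(C)$ of genus one and index $d$.
There are finitely many such subfields (\cite{Ta}; see also \cite{Ka}). The subfield
determines its intersection $\Qb(q)$ with $\Qb(t)$, together with the four places of
$\Qb(q)$ over which it ramifies. Since $q$ takes the values $0,1,\infty,\lambda$ at
these places, each subfield comes from at most $24$ pairs. Thus the number of pairs
is finite.

To see that it is bounded, consider the tuples $(\lambda,u,v,F_1)$ with
$\deg u,\deg v\leq d$, $\deg F_1\leq 2d$ and
\[uv(u-v)(u-\lambda v)=F_0F_1^2,\qquad \lambda(1-\lambda)\Res(u,v)\neq 0,\]
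where $\Res$ is the resultant of two binary forms of degree $d$. By B\'ezout's
theorem they form a variety with $O(1)$ irreducible components. The pair
$(\lambda,u/v)$ takes finitely many values, and so is constant on each component.
\end{proof}

Next we need a zero estimate. The first half of its proof is the theorem of Dwork
and Frobenius; cf.\ \cite{DGS}.

\begin{lem}\label{lem:zeros}
Let $f_1,\dotsc,f_k$ be analytic functions on $\mathcal{D}_a$ whose Wronskian has
no zeros there. Then a non-trivial linear combination of them has at most $2(k-1)$
zeros with $|t-a|\leq 1/p$.
\end{lem}
\begin{proof}
Let $W_i$ be the Wronskian of $f_1,\dotsc,f_i$, with $W_0=1$, and put
$w_i=W_i/W_{i-1}$ and $\partial=d/dt$. The monic operator of order $k$ that
annihilates the $f_i$ is
\[\partial^k+b_1\partial^{k-1}+\dotsb+b_k
=(\partial-w_k'/w_k)\dotsm(\partial-w_1'/w_1).\]
Its coefficients are analytic, since $W_k$ has no zeros. For $\varrho<1$, let
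$|\cdot|_\varrho$ be the Gauss norm of radius $\varrho$ about $a$. Every quotient
$w$ of analytic functions satisfies $|w'|_\varrho\leq\varrho^{-1}|w|_\varrho$. The
factorization therefore gives $|b_i|_\varrho\leq\varrho^{-i}$. Letting
$\varrho\to1$, we see that each $b_i$ has integral Taylor coefficients.

Let $f=\sum c_m(t-a)^m$ be a non-trivial combination of the $f_i$, scaled so that
$\max_{i<k}|f^{(i)}(a)|=1$. By differentiating the equation we obtain
$|f^{(m)}(a)|\leq 1$ for all $m$. Hence $|c_m|p^{-m}\leq p^{-m/2}$ for all $m$,
while $|c_i|p^{-i}\geq p^{-(k-1)}$ for some $i<k$. The maximum of $|c_m|p^{-m}$ can
thus be attained only when $m\leq 2(k-1)$. The lemma follows by Strassmann's
theorem.
\end{proof}

Let $\tau_1,\dotsc,\tau_n\in\Gal(\Qb/\Q)$. We indicate the conjugate of an object
under $\tau_i$ by a superscript $[i]$.

\begin{lem}\label{lem:wronskian}
Suppose that $F_0^{[1]},\dotsc,F_0^{[n]}$ are distinct. Then there is a set
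$\mathcal{B}\subset\Qb$ of at most $30dn^2$ points, containing the zeros of every
$M^{[i]}$, with the following property. If a disc $\mathcal{D}_a\subset\C_p$ does
not meet $\mathcal{B}$, and $\varphi_1,\dotsc,\varphi_n$ are analytic functions on
it with $(\varphi_i')^2=R^{[i]}$, then the Wronskian of
\begin{equation}\label{eq:system}
1,\ \varphi_1,\ \tfrac12\varphi_1^2,\ \dotsc,\ \varphi_n,\ \tfrac12\varphi_n^2
\end{equation}
has no zeros on $\mathcal{D}_a$.
\end{lem}
\begin{proof}
Define rational functions by $A_0=1$, $B_0=0$ and
\[A_{m+1}=A_m'+\frac{R'}{2R}A_m,\qquad B_{m+1}=B_m'+RA_m.\]
If $\varphi'=\psi$ and $\psi^2=R$, then, by induction,
\[\psi^{(m)}=A_m\psi,\qquad(\varphi\psi)^{(m)}=A_m\varphi\psi+B_m.\]
Put $\psi_i=\varphi_i'$. The Wronskian of (\ref{eq:system}) equals that of the $2n$
functions $\psi_i$, $\varphi_i\psi_i$. By column operations, it is
$\psi_1\dotsm\psi_n\Delta$, where $\Delta\in\Qb(t)$ is the determinant with columns
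\[(A_m^{[i]})_{0\leq m<2n},\qquad(B_m^{[i]})_{0\leq m<2n}\qquad(1\leq i\leq n).\]
By (\ref{eq:R}) and induction, $M^mA_m$ and $M^mB_m$ are polynomials of degree at
most $6dm$. Hence $\Delta\prod_i(M^{[i]})^{4n}$ is a polynomial of degree at most
$24dn^2$. Provided that $\Delta\neq0$, we may let $\mathcal{B}$ consist of the zeros
of this polynomial and those of the $M^{[i]}$.

It remains to show that $\Delta\neq0$. Choose $t_0\in\Qb$ at which no $M^{[i]}$
vanishes. Take $\varphi_i$ and $\psi_i=\varphi_i'$ in $\Qb[[t-t_0]]$ with
$\psi_i^2=R^{[i]}$. The computation above applies to these formal series, so it is
enough to prove that the $\psi_i$ and $\varphi_i\psi_i$ are linearly independent
over $\Qb$.

Let $\mathcal{F}=\Qb(t,\psi_1,\dotsc,\psi_n)$. The $R^{[i]}$ are distinct modulo
squares, so the $\psi_i$ are linearly independent over $\Qb(t)$. Each $\psi_i\,dt$
is a regular differential on the smooth projective model of $\mathcal{F}$, being a
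pull-back of $dx/y$ from $E^{[i]}$. Therefore no non-trivial constant combination of
the $\psi_i\,dt$ is exact in $\mathcal{F}$.

We claim that $1,\varphi_1,\dotsc,\varphi_n$ are linearly independent over
$\mathcal{F}$; the argument is Ostrowski's \cite{Os}. Otherwise, take a non-trivial
relation $\sum a_i\varphi_i\in\mathcal{F}$, $a_i\in\mathcal{F}$, with as few terms
as possible and with some $a_i=1$. Differentiation gives the shorter relation
$\sum a_i'\varphi_i\in\mathcal{F}$. Hence the $a_i$ are constants, and
$\sum a_i\psi_i\,dt$ is exact. This contradiction proves the claim.

Finally, suppose that $\sum(c_i\varphi_i+c_i')\psi_i=0$ with constants $c_i,c_i'$.
The claim gives $c_i=0$ for all $i$, and the independence of the $\psi_i$ then gives
$c_i'=0$.
\end{proof}

\begin{prop}\label{prop:degree}
Suppose that there is a run of length $N\geq 300d(r+1)^6$. Then $F_0$ has at most
$r(r+1)/2$ Galois conjugates, and
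\[[K:\Q]\ll r^2.\]
\end{prop}
\begin{proof}
Let $n=r(r+1)/2+1\leq(r+1)^2$, and suppose that $F_0$ has $n$ distinct conjugates
$F_0^{[i]}$. Let $\mathcal{B}$ be as in Lemma \ref{lem:wronskian}. Choose a prime
$p$ with $30dn^2<p\leq 60dn^2$. Some disc $\mathcal{D}_a$ does not meet
$\mathcal{B}$. On this disc, $F^{[i]}$ has no zeros, so $q^{[i]}$ omits
$0,1,\lambda^{[i]},\infty$. Lemma \ref{lem:log} provides points
$P^{[i]}(t)\in E^{[i]}(\C_p)$ with $x$-coordinate $q^{[i]}(t)$ such that
\[\varphi_i(t)=\log_{E^{[i]}}P^{[i]}(t)\]
is analytic and satisfies $(\varphi_i')^2=R^{[i]}$.

The maps $L_i(P)=\log_{E^{[i]}}(\tau_iP)$ are homomorphisms $\Gamma\to\C_p$. Such
homomorphisms form a vector space of dimension at most $r$, and so their squares lie
in a space of dimension at most $r(r+1)/2<n$. Hence $\sum c_iL_i^2=0$ on $\Gamma$
for some $c_i\in\C_p$, not all zero.

Let $1\leq j\leq N$ and $j\equiv a\bmod p$. Since $j$ is rational, $\tau_iP_j$ has
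$x$-coordinate $q^{[i]}(j)$. Thus $\tau_iP_j=\pm P^{[i]}(j)$ and
$L_i(P_j)^2=\varphi_i(j)^2$. It follows that $\sum c_i\varphi_i^2$ vanishes at every
such $j$. By Lemmas \ref{lem:zeros} and \ref{lem:wronskian}, there are at most $4n$
of them. Therefore $N<(4n+1)p\leq 300dn^3$, contrary to our assumption.

The degree $[K:\Q]$ is the number of conjugates of $(\lambda,q)$. The second
assertion thus follows from Lemma \ref{lem:tamme}.
\end{proof}

\subsection{Quasi-orthogonality and the height}
Suppose that $H$ is very large. We will see that many of the $P_j$ have length about
$\sqrt{H}$ in the Mordell--Weil lattice, while any signed sum of $m$ of them has
length $O(\sqrt{mH})$. This can happen only if $m\ll r$.

\begin{lem}\label{lem:low}
There is an integer $L\ll1$ such that, in any run, every block of $L$ consecutive
indices contains an index $j$ with
\[H\ll\hh(P_j)+\log N.\]
\end{lem}
\begin{proof}
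Let $Z\subset\Pl\times\Pl$ be the image of $t\mapsto(q(t),q(t+1))$. Let
$Y\subset E\times E$ be its preimage under $x\times x$. Then $Y$ is a curve of
degree $O(1)$, and each of its components maps onto $Z$.

Suppose that some component is a translate of an elliptic curve. The two pull-backs
of $dx/y$ to it are then non-zero and proportional. Their squares descend to $Z$,
and we obtain $R(t+1)=\mu R(t)$ for a constant $\mu\neq0$. The set of zeros and
poles of $R$ in $\Qb$ is finite and stable under $t\mapsto t+1$, and so it is empty.
Thus $R$ is constant, which is impossible, as $R$ is not a square.

We may therefore apply Prop.\ \ref{prop:ggk} to every component of $Y$. The points
$(P_j,P_{j+1})$ lie on $Y$, and each of them arises from at most $d$ indices $j$.
Let $\eta$ be the largest value of $\hh(P_j)$ on a block of $L$ indices. If $L$ is
large enough in terms of $d$, we conclude that $1+h(\lambda)\ll\eta$.

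We may assume that $L\geq 2d+1$. Take $2d+1$ indices $j$ in the block, and consider
the linear equations $u_1(j)=x(P_j)v_1(j)$ in polynomials $u_1,v_1$ of degree at
most $d$. For any solution, $uv_1-u_1v$ has $2d+1$ zeros and so vanishes. Hence
every solution is proportional to $(u,v)$. Cramer's rule and (\ref{eq:zimmer}) now
give $h(q)\ll\eta+\log N$.
\end{proof}

\begin{lem}\label{lem:sums}
For any set $J$ of $m\geq1$ indices in a run, and any choice of signs,
\[\hh\Bigl(\sum_{j\in J}\pm P_j\Bigr)\ll mH+m^2\log N.\]
\end{lem}
\begin{proof}
For $j\in J$, choose $T_j\in C$ with $t(T_j)=j$ such that $\pi(T_j)$ is $P_j$ with
the given sign. Put $w_j=w(T_j)$, so that $w_j^2=F(j)$. Let $k=\lceil m/2\rceil$. The
$m$ linear equations
\[a(j)+b(j)w_j=0\qquad(j\in J)\]
have a non-zero solution in polynomials $a,b$ of degree at most $k$.

Let $|F|_\nu$ be the largest absolute value of a coefficient of $F$ at a place
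$\nu$. Every entry of the system is at most $\max(1,|F|_\nu)$ at a finite place, and
at most $N^{O(m)}\max(1,|F|_\nu)$ at an infinite place. We may take the coefficients
of $a$ and $b$ to be zero or, up to sign, minors of order at most $m$. Summing over
all places, we find that the polynomial $\Theta=a^2-b^2F$ satisfies
\begin{equation}\label{eq:theta}
h(\Theta)\ll mH+m^2\log N.
\end{equation}
Note that $\Theta\neq0$, because $F$ is not a square.

The function $\theta=a+bw$ on $C$ has norm $\Theta$, and has poles only above
$t=\infty$. It has $\deg\Theta$ zeros above finite values of $t$, counted with
multiplicity. These include the $T_j$. Since $\deg\Theta\leq m+4d+1$, at most $4d+1$
zeros are left over, and each of them lies above a root of $\Theta$.

If $C$ has one point above $t=\infty$, its image under $\pi$ is $2$-torsion. If $C$
has two such points, their images are opposite. In that case the orders of the pole
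of $\theta$ at the two points are at most $k+2d$, and their sum is
$\deg\Theta\geq m\geq 2k-1$. They therefore differ by at most $4d+1$.

The divisor $\pi_*\operatorname{div}\theta$ is principal, so its points sum to zero
on $E$. Hence, up to torsion, $\sum\pm P_j$ is a sum of $O(1)$ points $\pm\pi(T)$,
where $t(T)$ is either $\infty$ or a root of $\Theta$. By (\ref{eq:zimmer}), each of
these points has $\hh(\pi(T))\ll h(t(T))+H$. The lemma follows from
(\ref{eq:theta}).
\end{proof}

\begin{prop}\label{prop:height}
There is a constant $c_0$, depending only on $d$, such that, if there is a run of
length $N\geq c_0r$, then
\[H\ll r\log N.\]
\end{prop}
\begin{proof}
We may assume that $H/\log N$ exceeds a large constant. Let $m\leq N/L$. By Lemma
\ref{lem:low}, there is a set $J$ of $m$ indices with $\hh(P_j)\gg H$.

Regard the $P_j$ as vectors in the Euclidean space $\Gamma\otimes\R$, and let $\xi$
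be a standard Gaussian vector in that space. The expectation of
$\sum_{j\in J}|\langle P_j,\xi\rangle|$ is $\sqrt{2/\pi}\sum_{j\in J}\hh(P_j)^{1/2}$,
whereas the expected length of $\xi$ is at most $\sqrt r$. By Cauchy--Schwarz, there
is a choice of signs for which $\hh(\sum_{j\in J}\pm P_j)\gg m^2H/r$. Lemma
\ref{lem:sums} now gives
\[\frac{H}{r}\ll\frac{H}{m}+\log N.\]
If $c_0$ is large enough, we can take $m$ to be so large a multiple of $r$ that the
term $H/m$ is absorbed into the left side.
\end{proof}

\subsection{The lattice of a run}
We collect what has been proved in the form in which it will be used.

\begin{cor}\label{cor:lattice}
Let $r$ be sufficiently large in terms of $d$. Suppose that there is a run of length
$N$, where $300d(r+1)^6\leq N\leq r^7$. Then $\hh(P_j)\leq r^{O(1)}$ for every $j$,
and $\hh(P)\geq r^{-O(1)}$ for every non-torsion point $P\in\Gamma$.
\end{cor}
\begin{proof}
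By Props.\ \ref{prop:degree} and \ref{prop:height}, we have $[K:\Q]\ll r^2$ and
$H\ll r\log r$. The first assertion holds because $\hh(P_j)\ll H+\log N$.

Since $x(P_j)\in K$, the group $\Gal(\Qb/K)$ acts on $P_j$ through a character with
values $\pm1$. Every $P\in\Gamma$ can thus be written as $\sum_\chi P_\chi$, where
$\chi$ runs over distinct such characters and $\sigma P_\chi=\chi(\sigma)P_\chi$.
The height pairing is Galois invariant, so the $P_\chi$ are mutually orthogonal. If
$P$ is not torsion, then some $P_\chi$ is not torsion, and $\hh(P)\geq\hh(P_\chi)$.
The point $P_\chi$ is defined over a field of degree at most $2[K:\Q]$. Now apply
Prop.\ \ref{prop:masser}.
\end{proof}

\section{Progressions and ranks}
Write $X$ for the shift operator, so that $(Xf)(s)=f(s+1)$. The operator $(X-1)^k$
shrinks a logarithm $p$-adically by about $p^{-k}$. However, it may enlarge each of
$r$ independent vectors by $2^k$, and this loss outweighs the gain. We shall use
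instead the polynomials
\[G_n(X)=\prod_{0\leq i<j\leq n}(X^{j-i}-1)\qquad(n\geq1).\]
The polynomial $G_n$ has $k_n=n(n+1)/2$ factors and degree at most $n^3$. Its
factors are among those of $G_{n+1}$. Up to a power of $X$, it is the Vandermonde
determinant of $1,X,\dotsc,X^n$. Hence the absolute values of its coefficients sum
to at most $(n+1)!$, which is much smaller than $2^{k_n}$.

\subsection{Differences of the logarithm}
In the following lemma, the differences are compared with one another, and no
absolute lower bound is asserted. This is what makes the lemma uniform in $E$ and
$q$.

Put $\ell=6d$. For a power series $f$ in $s$ that converges on $|s|\leq1$, let
$\|f\|$ be the largest absolute value of its coefficients. This norm is
multiplicative, and $\|f'\|\leq\|f\|$.

\begin{lem}\label{lem:differences}
Let $p>2\ell+2$, and suppose that $M$ has no zeros on $\mathcal{D}_a$. Let $P(t)$ be
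as in Lemma \ref{lem:log}, and put $f(s)=\log_EP(a+ps)$. Then, for
$1\leq n\leq n'$,
\begin{equation}\label{eq:attained}
\max_{s=0,1,\dotsc,2\ell}|(G_nf)(s)|=\|G_nf\|>0
\end{equation}
and
\begin{equation}\label{eq:decay}
\|G_{n'}f\|\leq p^{\,\ell-(k_{n'}-k_n)}\|G_nf\|.
\end{equation}
\end{lem}
\begin{proof}
Let $\mathcal{K}$ be the set of power series $\phi$, convergent on $|s|\leq1$, such
that
\begin{equation}\label{eq:class}
\|\phi^{(k+m)}\|\leq p^{\,\ell-m}\|\phi^{(k)}\|\qquad\text{for all }k,m\geq0.
\end{equation}
It is stable under differentiation and under multiplication by scalars.

{\em The derivative $\psi=f'$ lies in $\mathcal{K}$.} We have
$\psi(s)^2=p^2R(a+ps)$. By (\ref{eq:R}), it follows that $A\psi'=B\psi$, where
\[A(s)=\frac{M(a+ps)}{M(a)},\qquad B(s)=\frac{p\,M_1(a+ps)}{M(a)}.\]
Both $V/V(a)$ and $F/F(a)$ have integral coefficients as polynomials in $t-a$. Hence
$\|A\|=1$, $\|A^{(i)}\|\leq p^{-i}$ and $\|B^{(i)}\|\leq p^{-i-1}$. Also
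$\deg A\leq\ell$ and $\deg B<\ell$. Differentiating $k$ times, we obtain
\[A\psi^{(k+1)}=\sum_{i=0}^{\min(k,\ell-1)}
\left(\binom{k}{i}B^{(i)}-\binom{k}{i+1}A^{(i+1)}\right)\psi^{(k-i)}.\]
Put $x_k=p^k\|\psi^{(k)}\|$. The identity shows that each $x_k$ with $k\geq\ell$ is
at most the maximum of its $\ell$ predecessors. Moreover $x_{k+1}\leq px_k$ for all
$k$. Therefore
\[x_{k+m}\leq\max(x_k,\dotsc,x_{k+\ell-1})\leq p^{\,\ell}x_k,\]
which is (\ref{eq:class}).

{\em Two properties of $\mathcal{K}$.} Let $\phi\in\mathcal{K}$ with $\|\phi\|=1$.
The coefficient of $s^m$ in $\phi$ has absolute value at most $p^{\,\ell-m/2}$. The
reduction $\bar\phi$ of $\phi$ modulo the maximal ideal is thus a non-zero
polynomial of degree at most $2\ell$. Since $0,1,\dotsc,2\ell$ are distinct modulo
$p$, we have
\begin{equation}\label{eq:sup}
\max_{s=0,1,\dotsc,2\ell}|\phi(s)|=\|\phi\|.
\end{equation}
For a positive integer $b$, define
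\[U_b\phi=\sum_{m\geq0}\frac{b^m}{(m+1)!}\,\phi^{(m)}.\]
The terms with $m\geq p-1$ have norm at most $p^{\,\ell+(1-m)/2}<1$. The terms with
$1\leq m\leq p-2$ are integral, and their reductions have degree less than that of
$\bar\phi$. Hence $\|U_b\phi\|=\|\phi\|$. By scaling, this equality and
(\ref{eq:sup}) hold for all $\phi\in\mathcal{K}$. Applying the equality to the
derivatives of $\phi$, we see that $U_b$ maps $\mathcal{K}$ to itself.

{\em Conclusion.} By Taylor's formula, $X^b-1=b\,U_b\,\frac{d}{ds}$. If
$G_n=\prod_{i=1}^{k_n}(X^{b_i}-1)$, it follows that
\[G_nf=b_1\dotsm b_{k_n}\,U_{b_1}\dotsm U_{b_{k_n}}\psi^{(k_n-1)}.\]
Thus $G_nf\in\mathcal{K}$, and
\[\|G_nf\|=|b_1\dotsm b_{k_n}|\cdot\|\psi^{(k_n-1)}\|.\]
This is positive: $R$ is not a square, so $\psi$ is not a polynomial. Now
(\ref{eq:attained}) follows from (\ref{eq:sup}). Since the factors of $G_n$ are
among those of $G_{n'}$, the bound (\ref{eq:decay}) follows from (\ref{eq:class})
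for $\psi$.
\end{proof}

\subsection{Bounding the length}
We can now prove the main result. In its statement we allow $q(j)=\infty$, in which
case $P_j$ is the origin.

\begin{thm}\label{thm:main}
Let $E$ be an elliptic curve over $\C$, given by a Weierstrass equation. Let
$q\in\C(t)$ have degree $d\geq1$. Let $P_1,\dotsc,P_N\in E(\C)$ satisfy
$x(P_j)=q(j)$, and suppose that they generate a group of rank at most $r$, where
$r\geq2$. Then
\[N\ll r^6(\log r)^3.\]
The implied constant depends only on $d$.
\end{thm}
\begin{proof}
{\em Reduction to a run.} An affine change of $x$ puts $E$ in Legendre form, and does
not alter the degree of $q$. Since $q$ has at most $d$ poles, some block of
$\lfloor N/(d+1)\rfloor$ consecutive indices contains none of them. After passing to
this block and translating $t$, we may assume that $q(j)\neq\infty$ for all $j$.

Write $q=u/v$ in lowest terms, with $v$ monic. Let $\mathcal{R}\subset\C$ be the
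$\Q$-algebra generated by $\lambda$, the coefficients of $u$ and $v$, the numbers
$y(P_j)$, and the inverses of $\lambda(1-\lambda)$, $\Res(u,v)$ and the $v(j)$. Then
$E$ is an elliptic curve over $\mathcal{R}$, and $P_j\in E(\mathcal{R})$. By the
Nullstellensatz there is a homomorphism $\mathcal{R}\to\Qb$. Specialization along it
preserves the degree of $q$ and every linear relation among the $P_j$. It is
therefore enough to bound the length of a run, in the sense of \S\ref{subs:runs}.

{\em Choice of parameters.} Let $c_1$ be large in terms of $d$, and let $c_2$ be
large in terms of $c_1$ and $d$. As $r$ is only an upper bound for the rank, we may
assume that it is an integer, large in terms of all three. Put
\[T=\lceil c_1r\log r\rceil,\qquad N=\lceil c_2r^6(\log r)^3\rceil,\]
and suppose that there is a run of length $N$. We shall obtain a contradiction. We
have $T\leq r^2$ and $300d(r+1)^6\leq N\leq r^7$. Thus Cor.\ \ref{cor:lattice}
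applies, and the implied constants below do not depend on $c_1$ or $c_2$.

Choose a prime $p$ with $2\ell+2<p\leq4\ell+4$. Since $\deg M\leq\ell$, there is an
$a\in\{1,\dotsc,p\}$ such that $M$ has no zeros on $\mathcal{D}_a$. Let $P(t)$ and
$f$ be as in Lemma \ref{lem:differences}. Put $S=\lfloor N/p\rfloor-1$ and
\[Q_s=P(a+ps)\qquad(0\leq s\leq S).\]
Then $Q_s=\pm P_{a+ps}\in\Gamma$, and $\log_EQ_s=f(s)$. By our choice of $c_2$,
\begin{equation}\label{eq:room}
S\geq\bigl((r+1)T\bigr)^3+2\ell.
\end{equation}

{\em A chain of lattices.} Let $\Lambda$ be the Euclidean lattice
$\Gamma/\Gamma_{\mathrm{tors}}$. The homomorphism $\log_E$ vanishes on torsion, and
so is defined on $\Lambda$. For $1\leq n\leq(r+1)T$, write
$G_n=\sum_ig_{n,i}X^i$. Let $\Lambda_n\subset\Lambda$ be generated by the points
\begin{equation}\label{eq:generators}
\sum_ig_{n,i}\,Q_{s+i}\qquad(0\leq s\leq S-\deg G_n).
\end{equation}
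Since $G_n$ divides $G_{n+1}$ in $\Z[X]$, we have $\Lambda_{n+1}\subset\Lambda_n$.
The logarithm of the point (\ref{eq:generators}) is $(G_nf)(s)$. By (\ref{eq:room})
and (\ref{eq:attained}),
\begin{equation}\label{eq:size}
\max_{P\in\Lambda_n}|\log_EP|=\|G_nf\|>0.
\end{equation}
The $r+1$ lattices $\Lambda_T\supset\Lambda_{2T}\supset\dotsb\supset\Lambda_{(r+1)T}$
thus have ranks between $1$ and $r$. Two consecutive ones, say $\Lambda_n$ and
$\Lambda_{n'}$ with $n'=n+T$, must have the same rank $\rho$. Let
$I=[\Lambda_n:\Lambda_{n'}]$.

{\em The index is large.} We have $I\Lambda_n\subset\Lambda_{n'}$. By
(\ref{eq:size}) and (\ref{eq:decay}), the $p$-adic absolute value of $I$ is at most
$p^{\,\ell-(k_{n'}-k_n)}$. Since $k_{n'}-k_n\geq Tn'/2$, this gives
\begin{equation}\label{eq:large}
\log I\geq\tfrac12Tn'-\ell.
\end{equation}

{\em The index is small.} By Cor.\ \ref{cor:lattice}, the generators of
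$\Lambda_{n'}$ have length at most $(n'+1)!\,r^{O(1)}$. By Hadamard's inequality,
the covolume of $\Lambda_{n'}$ is at most the $\rho$th power of this quantity. By the
same corollary, every non-zero vector of $\Lambda_n$ has length at least
$r^{-O(1)}$. Minkowski's theorem then shows that the covolume of $\Lambda_n$ is at
least $r^{-O(\rho)}$. The index $I$ is the ratio of the two covolumes. Since
$\rho\leq r$ and $n'\leq2r^3$, we obtain
\begin{equation}\label{eq:small}
\log I\ll r\,n'\log r.
\end{equation}

Together, (\ref{eq:large}) and (\ref{eq:small}) give $T\ll r\log r$. This is false
if $c_1$ is large enough.
\end{proof}

\subsection{Consequences for Bremner's problem}
\begin{cor}\label{cor:bremner}
Let $E$ be an elliptic curve over $\C$, given by a Weierstrass equation. Let
$\Gamma\subset E(\C)$ be a subgroup of rank at most $r$, where $r\geq2$. Let
$\alpha,\beta\in\C$ with $\beta\neq0$. Suppose that $x(\Gamma)$ contains
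\[\{\alpha+j\beta:1\leq j\leq N\}\qquad\text{or}\qquad
\{(\alpha+j\beta)^2:1\leq j\leq N\}.\]
Then $N\ll r^6(\log r)^3$, with an absolute implied constant. In particular, if $N$
exceeds an absolute constant, then $\Gamma$ has rank $\gg N^{1/6}(\log N)^{-1/2}$.
\end{cor}
\begin{proof}
Apply Thm.\ \ref{thm:main} with $q(t)=\alpha+\beta t$ or $q(t)=(\alpha+\beta t)^2$.
\end{proof}

\begin{cor}\label{cor:quartic}
The conclusion of Cor.\ \ref{cor:bremner} remains true if $x$ is replaced by any
function of degree two on $E$. In particular, it holds for the first coordinate on a
quartic model.
\end{cor}
\begin{proof}
A function of degree two has the form $P\mapsto\mu(x(P-P_0))$, where $P_0$ is one of
its ramification points and $\mu$ is a M\"obius transformation. Apply Thm.\
\ref{thm:main} to $\mu^{-1}\circ q$ and to the group generated by $\Gamma$ and $P_0$,
which has rank at most $r+1$.
\end{proof}

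\begin{Rem}
The two points with a given $x$-coordinate differ only by a sign. We used this in
Prop.\ \ref{prop:degree}, when we squared the logarithms, and again in Thm.\
\ref{thm:main}, when we moved all the points of a residue class onto one analytic
branch. For a general function of degree three or more, the points of a progression
may be scattered over unrelated branches. This is why the argument does not extend as
it stands to $y$-coordinates.
\end{Rem}

\begin{thebibliography}{GFP3}

\bibitem[At]{At} F. V. Atkinson, On a problem of Erd\H{o}s and Szekeres,
{\em Canad. Math. Bull.} {\bf 4} (1961), 7--12.

\bibitem[BD]{BD} J. S. Balakrishnan and N. Dogra, An effective Chabauty--Kim
theorem, {\em Compos. Math.} {\bf 155} (2019), 1057--1075.

\bibitem[BMZ]{BMZ} E. Bombieri, D. Masser and U. Zannier, Intersecting a curve with
algebraic subgroups of multiplicative groups, {\em Int. Math. Res. Not.} (1999),
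no.\ 20, 1119--1140.

\bibitem[Br]{Br} A. Bremner, On arithmetic progressions on elliptic curves,
{\em Experiment. Math.} {\bf 8} (1999), 409--413.

\bibitem[BST]{BST} A. Bremner, J. H. Silverman and N. Tzanakis, Integral points in
arithmetic progression on $y^2=x(x^2-n^2)$, {\em J. Number Theory} {\bf 80} (2000),
187--208.

\bibitem[CHM]{CHM} L. Caporaso, J. Harris and B. Mazur, Uniformity of rational
points, {\em J. Amer. Math. Soc.} {\bf 10} (1997), 1--35.

\bibitem[Ch]{Choi} S. Choi, Additive rigidity for $x$-coordinates of rational points
on elliptic curves, arXiv:2510.03828.

\bibitem[Co]{Co} R. F. Coleman, Effective Chabauty, {\em Duke Math. J.} {\bf 52}
(1985), 765--770.

\bibitem[Da]{Da} S. David, Points de petite hauteur sur les courbes elliptiques,
{\em J. Number Theory} {\bf 64} (1997), 104--129.

\bibitem[DGS]{DGS} B. Dwork, G. Gerotto and F. J. Sullivan, {\em An introduction to
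$G$-functions}, Princeton University Press, 1994.

\bibitem[GGK]{GGK} Z. Gao, T. Ge and L. K\"uhne, The uniform Mordell--Lang
conjecture, {\em Publ. Math. IH\'ES} {\bf 143} (2026).

\bibitem[GFP]{GFP} N. Garcia-Fritz and H. Pasten, Elliptic curves with long
arithmetic progressions have large rank, {\em Int. Math. Res. Not.} (2021), no.\ 10,
7394--7432.

\bibitem[GFP2]{GFP2} N. Garcia-Fritz and H. Pasten, A note on Bremner's conjecture
and uniformity, arXiv:2604.04850.

\bibitem[GFP3]{GFP3} N. Garcia-Fritz and H. Pasten, Patterns on elliptic curves
beyond Bremner's conjecture, arXiv:2605.14962.

\bibitem[GR]{GR} \'E. Gaudron and G. R\'emond, Nombre de petits points sur une
vari\'et\'e ab\'elienne, {\em J. Inst. Math. Jussieu} {\bf 24} (2025).

\bibitem[HMS]{HMS} J. Harrison, A. Mudgal and H. Schmidt, Uniform sum-product
phenomenon for algebraic groups and Bremner's conjecture, arXiv:2603.06483.

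\bibitem[HV]{HV} H. A. Helfgott and A. Venkatesh, Integral points on elliptic curves
and $3$-torsion in class groups, {\em J. Amer. Math. Soc.} {\bf 19} (2006), 527--550.

\bibitem[KS]{KS} M. Kamel and M. Sadek, On sequences of consecutive squares on
elliptic curves, {\em Glas. Mat. Ser. III} {\bf 52} (2017), 45--52.

\bibitem[Ka]{Ka} E. Kani, Bounds on the number of non-rational subfields of a
function field, {\em Invent. Math.} {\bf 85} (1986), 185--198.

\bibitem[Ma]{Ma} D. W. Masser, Counting points of small height on elliptic curves,
{\em Bull. Soc. Math. France} {\bf 117} (1989), 247--265.

\bibitem[OA]{OA} OpenAI, Vojta's conjecture and strong Bombieri--Lang, preprint,
December 2026, \texttt{github.com/openai/math}.

\bibitem[Os]{Os} A. Ostrowski, Sur les relations alg\'ebriques entre les
int\'egrales ind\'efinies, {\em Acta Math.} {\bf 78} (1946), 315--318.

\bibitem[Pa]{Pa} P. L. Pacelli, Uniform boundedness for rational points, {\em Duke
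Math. J.} {\bf 88} (1997), 77--102.

\bibitem[Po]{Po} G. P\'olya, \"Uber ganzwertige ganze Funktionen, {\em Rend. Circ.
Mat. Palermo} {\bf 40} (1915), 1--16.

\bibitem[Si1]{Si1} J. H. Silverman, {\em The arithmetic of elliptic curves},
Springer, 1986.

\bibitem[Si2]{Si2} J. H. Silverman, Heights and elliptic curves, in {\em Arithmetic
geometry}, Springer, 1986, 253--265.

\bibitem[Ta]{Ta} G. Tamme, Teilk\"orper h\"oheren Geschlechts eines algebraischen
Funktionenk\"orpers, {\em Arch. Math.} {\bf 23} (1972), 257--259.

\bibitem[Zi]{Zi} H. G. Zimmer, On the difference of the Weil height and the
N\'eron--Tate height, {\em Math. Z.} {\bf 147} (1976), 35--51.

\end{thebibliography}
\end{document}
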